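\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Wave operators for NLS in $L^2$]{Long-time asymptotics and wave operators for the defocusing NLS with square-integrable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an explicit asymptotic formula for every $L^2$ solution of the defocusing cubic Schr\"odinger equation on the line. It is the Zakharov--Manakov formula with an additional phase produced by the tails of the initial datum $u_0$. Two sharp results follow. Classical modified scattering holds if $\log(2+|x|)u_0\in L^2$, and this weight is optimal. A regular nonzero final state is attained by exactly one solution with $\log R\int_{|x|>R}|u_0|^2\to0$. If that quantity is only required to be bounded, the same state is attained on a dense subset of an infinite-dimensional torus of initial data.
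\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Denisov and Young \cite{DY} proved that a Jacobi matrix in the Szeg\H{o} class has complete wave operators if its Verblunsky coefficients satisfy $\log n\sum_{s=n}^{2n}|\gamma_s|^2\to0$. Denisov \cite{Dsharp} then showed that boundedness of this quantity is not enough. The obstruction, which comes from \cite{Dpoint}, is a logarithmic accumulation of the argument in the $SU(1,1)$ nonlinear Fourier transform (NLFT) of square-summable data. The NLFT on the line solves the equation
\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u=2|u|^2u,\qquad u(0)=u_0\in L^2(\R),
\end{equation}
and a similar accumulation affects the scattering theory of \eqref{nls}. In this paper, we compute the accumulated argument for all $u_0\in L^2(\R)$ and obtain sharp conditions for the nonlinear wave operator.

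Equation \eqref{nls} is globally well-posed in $L^2(\R)$ and preserves the norm \cite{Ts}. We say that $V\in L^2(\R)$ is the \emph{final state} of $u$ if
\begin{equation}\label{final}
\lim_{t\to+\infty}\bigl\|e^{it\xi^2}\widehat u(t,\xi)-V(\xi)e^{-i|V(\xi)|^2\log t}\bigr\|_2=0.
\end{equation}
The modified wave operator is the correspondence $V\mapsto u_0$, and its completeness is the existence of a final state. The asymptotics \eqref{final} was found by Zakharov and Manakov \cite{ZM}. Deift and Zhou \cite{DZ} proved it for $u_0\in H^1$ with $xu_0\in L^2$. Hayashi and Naumkin \cite{HN} proved it for small data in $H^s$ with weight $|x|^s$, $s>\frac12$. Modified wave operators were constructed by Ozawa \cite{Oz} for small regular $V$; see \cite{KM} for large $V$.

We now recall the NLFT, using the normalization of \cite{BD,FT}. Consider
\begin{equation}\label{zs}
\partial_x\psi=\Bigl(-\frac{iz}2\sigma_3+Q\Bigr)\psi,\qquad
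Q=\begin{pmatrix}0&\bar q\\ q&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
If $q$ has compact support, the solution that equals $(e^{-izx/2},0)$ near $-\infty$ equals $(a(z)e^{-izx/2},b(z)e^{izx/2})$ near $+\infty$. For $q\in L^2(\R)$, the pair $(a,b)$ is defined on $\R$ as the limit in measure over truncations. It satisfies $|a|^2-|b|^2=1$ and the nonlinear Plancherel identity
\begin{equation}\label{planch}
\int_\R\rho[q]\,d\xi=\|q\|_2^2,\qquad \rho[q]:=\pi^{-1}\log|a|.
\end{equation}
Let $(a,b)$ be the NLFT of $u_0$, put $\rho=\rho[u_0]$, and define $w$ by
\[
u(t,x)=(2it)^{-1/2}e^{ix^2/(4t)}\,w\bigl(t,x/(2t)\bigr),\qquad t>0.
\]
The result closest to ours is the following.

\begin{theorem}[X. Chen, \cite{Ch}]\label{chen}
For every $u_0\in L^2(\R)$, there are unimodular functions $\omega_t$, determined by $u_0$, such that $\|w(t)-\sqrt\rho\,\omega_t\|_2\to0$. For some $u_0\in L^2(\R)$, the solution has no final state.
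\end{theorem}

Our main result is a closed formula for the phase. Its proof does not use Theorem~\ref{chen}. Introduce the tail quantities
\[
\cN(R)=\int_{|x|>R}|u_0|^2dx,\qquad
\rho_y=\begin{cases}\rho[u_0\chi_{(y,\infty)}],&y>0,\\ \rho[u_0\chi_{(-\infty,y)}],&y<0,\end{cases}
\]
and the functions
\begin{gather*}
W=\sqrt\rho\,\sgn\bigl(ab\,\Gamma(1+i\rho)\bigr),\\
Z_t(\xi)=2\int_0^\infty\frac{v\,\rho(\xi-v)}{v^2+(2t)^{-1}}\,dv,\qquad
T_t(\xi)=2\int_\R\frac{|v|\,\rho_{2tv}(\xi-v)}{v^2+(2t)^{-1}}\,dv .
\end{gather*}

\begin{theorem}\label{main}
For every $u_0\in L^2(\R)$, we have $Z_t,T_t\in L^1_{\rm loc}(\R)$ and
\begin{equation}\label{formula}
\lim_{t\to+\infty}\bigl\|w(t)-We^{-iZ_t+iT_t}\bigr\|_2=0.
\end{equation}
The same holds with $e^{it\xi^2}\widehat u(t)$ in place of $w(t)$. Moreover, $T_t\to0$ in $L^1_{\rm loc}(\R)$ if
\begin{equation}\label{small}
\lim_{R\to\infty}\cN(R)\log R=0.
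\end{equation}
\end{theorem}

For Schwartz data, \eqref{formula} is the Zakharov--Manakov formula. The term $T_t$ accounts for the waves of frequency $\xi-v$ that start beyond the point $2tv$: at time $t$, they have not yet crossed the ray $x=2t\xi$.

The first consequence is the optimal weight for completeness.

\begin{theorem}\label{weight}
If $\log(2+|x|)u_0\in L^2(\R)$, then $u$ has the final state $V=We^{-iZ_\infty}$, where
\begin{equation}\label{zinf}
Z_\infty(\xi)=\rho(\xi)\log2+2\int_0^1\frac{\rho(\xi-v)-\rho(\xi)}v\,dv+2\int_1^\infty\frac{\rho(\xi-v)}v\,dv
\end{equation}
and the first integral converges at $0$ in $L^1_{\rm loc}(\R)$. Conversely, let $\omega\ge1$ be nondecreasing with $\liminf_{R\to\infty}\omega(R)/\log R=0$. Then the data for which a final state exists form a meager subset of $L^2(\R,\omega(|x|)^2dx)$.
\end{theorem}

The second consequence is that \eqref{small} is the sharp condition under which the wave operator is single-valued.

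\begin{theorem}\label{wave}
Let $V\in L^\infty(\R)\cap H^s(\R)$ for some $s>0$.

{\rm(a)} Exactly one solution satisfying \eqref{small} has the final state $V$.

{\rm(b)} Suppose $s>\frac12$ and $V\ne0$. Then the data $u_0$ that satisfy
\begin{equation}\label{big}
\limsup_{R\to\infty}\cN(R)\log R<\infty
\end{equation}
and produce the final state $V$ are $L^2$-dense in $\{q\in L^2(\R):\rho[q]=|V|^2\}$.
\end{theorem}

By Lemma~\ref{inverse} below, the last set is an infinite-dimensional torus parametrized by $\sgn b$. Hence every nonzero Schwartz function, however small, is the final state of infinitely many $L^2$ solutions.

The boundedness of $V$ in (a) cannot be dropped, because the NLFT is not injective on $L^2$ (see \cite{VY,TT,BD}). For example, the data $(1-x)^{-1}\chi_{x<0}$ and $-(1+x)^{-1}\chi_{x>0}$ both have $a=1+i/z$ and $b=i/z$. By Theorem~\ref{weight}, they produce the same final state, and $|V|^2=\frac1{2\pi}\log(1+\xi^{-2})$. We do not decide whether every $V\in L^2(\R)$ is a final state.

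The proof of Theorem~\ref{main} has two parts. A compactness argument at the scale $\sqrt t$ reduces the problem to the argument of a truncated NLFT of $u(t)$. That argument receives contributions from about $\log t$ scales. Lemma~\ref{transport} transports them back to $t=0$ with summable errors.

\medskip
\noindent\textbf{Notation}
\begin{itemize}
\item $\widehat f(\xi)=(2\pi)^{-1/2}\int f(x)e^{-ix\xi}dx$, and $H^s$ is the Sobolev space.
\item $\mathbf H^p$ is the Hardy space in the upper half-plane $\CC_+$, and $\cH=(z+i)\mathbf H^2$. The orthogonal projection of $L^2(\R)$ onto $\overline{\mathbf H^2}$ is denoted by $\PP$.
\item $\sgn z=z/|z|$ and $\sgn0=0$.
\item $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and $\widetilde p(z)=\sigma_1\overline{p(\bar z)}$ for a $\CC^2$-valued function $p$.
\item An interval $I$ has center $c_I$ and length $|I|$, and $z_I=c_I+i|I|$.
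\item Convergence in measure is understood on each bounded interval.
\item $A\lesssim B$ stands for $A\le CB$. In Section~\ref{s2} and the Appendix, $C$ is absolute. In Sections~\ref{s3} and \ref{s4}, it may depend on the fixed data.
\end{itemize}

\section{Proof of Theorem \ref{main}}\label{s2}

\subsection{Jost solutions}
We start with standard facts; see \cite[Section 2]{BD} and \cite[Section 12]{Dkrein}. For $q\in L^2(\R)$ and $z\in\CC_+$, system \eqref{zs} has the matrix solution $P(x,z)e^{-izx\sigma_3/2}$, where
\[
P=(p^-,p^+)=\begin{pmatrix}a_-&b_+\\ b_-&a_+\end{pmatrix},\qquad
p^-(-\infty,z)=\binom10,\qquad p^+(+\infty,z)=\binom01 .
\]
The matrix $P$ is analytic in $z$, $\det P=a$, and $a_\pm(x,\cdot)$ is the coefficient $a$ of the potential $q\chi_{\pm(y-x)>0}$. Put $H=\log|a|$ and $m_\pm=\log|a_\pm|$. The function $a$ is outer, and
\begin{equation}\label{outer}
\log a(z)=\frac i\pi\int_\R\frac{H(s)}{z-s}\,ds .
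\end{equation}
The same holds for $a_\pm$. Thus $H$ and $m_\pm$ are nonnegative harmonic functions, and their integrals over horizontal lines are at most $\pi\|q\|_2^2$. For each $x$ and a.e.\ $\xi\in\R$,
\begin{equation}\label{jump}
|a_\pm|^2-|b_\pm|^2=1,\qquad p^-=a\,\widetilde p^{\,+}+be^{i\xi x}p^+ .
\end{equation}

The matrices $G=\left(\begin{smallmatrix}a&\bar b\\ b&\bar a\end{smallmatrix}\right)$ of consecutive intervals multiply. Since $|a|=\cosh\log\|G\|$ and the function $\sqrt{\log\cosh r}$ is increasing and subadditive for $r\ge0$, \eqref{planch} gives
\begin{equation}\label{trunc}
\bigl\|\sqrt{\rho[q]}-\sqrt{\rho[q\chi_{(-R,R)}]}\bigr\|_2\le2\|q\|_{L^2(|x|>R)} .
\end{equation}
On a bounded interval, the solutions of \eqref{zs} are continuous with respect to weak $L^2$ convergence of $q$. By \eqref{planch}, a tail of small norm has $G$ close to the identity in measure. We get the following property.

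\smallskip
\noindent(C) \emph{If $q_n\to q$ weakly in $L^2$ and $\sup_n\|q_n\|_{L^2(|x|>R)}\to0$ as $R\to\infty$, then $(a_n,b_n)\to(a,b)$ in measure and $P_n(x,\cdot)\to P(x,\cdot)$ in $\CC_+$. If $q_n\to q$ in norm, then also $\rho[q_n]\to\rho[q]$ in $L^1$.}
\smallskip

For Schwartz solutions of \eqref{nls}, the NLFT of $u(t)$ is $(a,e^{-it\xi^2}b)$, see \cite{FT}. By (C), this remains true for $L^2$ solutions. We write $P(t,x,z)$, $m_\pm(t,x,z)$, and so on, when $q=u(t)$. Finally, let
\[
f_\pm=\frac{b_\pm}{a_\pm},\qquad \fe=\sum_\pm\frac{|f_\pm|^2}{1-|f_\pm|^2},\qquad\text{so that}\quad a=a_-a_+(1-f_-f_+).
\]

\begin{lemma}\label{basic}
Let $\eta=\im z>0$ and $L>0$. Then $|f_\pm|<1$ and
\begin{gather}
|f_\pm(x,z)|\le e^{-\eta L}+\sqrt{2/\eta}\,\|q\|_{L^2(x-L,x+L)},\label{ric}\\
\int_\R\fe(x,z)\,dx=\frac{2H(z)}\eta,\qquad m_\pm\le H+\fe,\qquad m_\pm\le\|q\|_2\sqrt{H/\eta},\label{ent}\\
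|a_\pm/a|^2\le\re\frac{1+f_-f_+}{1-f_-f_+}.\label{major}
\end{gather}
In particular, the entries of $P(x,\cdot)/a$ belong to $\cH$.
\end{lemma}

\begin{proof}
The two signs are symmetric. From \eqref{zs},
\[
(|a_-|^2-|b_-|^2)'=2\eta|b_-|^2,\qquad f_-'=izf_-+q-\bar qf_-^2,\qquad(\log a_-)'=\bar qf_- .
\]
The first identity gives $|a_-|^2(1-|f_-|^2)\ge1$, and the second then gives \eqref{ric}. So $f_\pm\to0$ as $|x|\to\infty$. The function $m_-+\frac12\log(1-|f_-|^2)$, which is a version of the entropy used in \cite{BD}, therefore increases from $0$ to $H(z)$. Its derivative is $\eta|f_-|^2/(1-|f_-|^2)$. This proves the first two claims in \eqref{ent}, and the third follows by the Cauchy--Schwarz inequality. Lastly,
\[
\Bigl|\frac{a_+}a\Bigr|^2=\frac1{|a_-|^2|1-f_-f_+|^2}\le\frac{1-|f_-f_+|^2}{|1-f_-f_+|^2},
\]
which is \eqref{major}. Its right-hand side is a harmonic majorant.
\end{proof}

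\subsection{The local limit}
Let $D_p$ be the parabolic cylinder function. Up to a factor, it is the only solution of $y''+(p+\frac12-\frac{v^2}4)y=0$ that decays as $v\to+\infty$. By \cite[Chapter 12]{DLMF}, $v^{-p}e^{v^2/4}D_p(v)\to1$ as $v\to\infty$ along rays with $|\arg v|<\frac{3\pi}4$, and
\begin{equation}\label{weber}
\frac{D_p'(0)}{D_p(0)}=-\frac{\sqrt2\,\Gamma(\frac{1-p}2)}{\Gamma(-\frac p2)},\qquad
D_p(0)D_p'(0)=-\frac{\sqrt{\pi/2}}{\Gamma(-p)} .
\end{equation}
For $\nu\ge0$, put $E_\nu(\zeta)=e^{-i\zeta^2/2}D_{-i\nu}(\sqrt2e^{-i\pi/4}\zeta)$. Then
\begin{equation}\label{Easy}
\lim_{R\to+\infty}(2R^2)^{i\nu}\sgn E_\nu(iR)^2=1 .
\end{equation}
We also use a form of Liouville's theorem: an entire function bounded by $C(1+|z|)^N|\im z|^{-2}$ is a polynomial. To see that, average the logarithm of the bound over unit discs.

\begin{lemma}\label{local}
Let $q_n\in L^2(\R)$ be bounded in $L^2_{\rm loc}(\R)$. Suppose that $a_n(\zeta)\to A$ and $e^{i\zeta^2}b_n(\zeta)\to B$ in measure, where $A,B$ are constants. Put $\nu=\pi^{-1}\log|A|$. Then, along a subsequence,
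\[
q_n(y)\to(2i)^{-1/2}\mathsf w\,e^{iy^2/4}\ \text{ weakly in }L^2_{\rm loc},\qquad
a_{-,n}(0,\zeta)\to\mathsf c\,E_\nu(\zeta)\ \text{ in }\CC_+,
\]
with constants that satisfy $|\mathsf w|^2=\nu$ and $\sqrt{2\pi}\,\mathsf w\mathsf c^2=(\sgn A)\,B\,\Gamma(1+i\nu)$.
\end{lemma}

\begin{proof}
\emph{Step 1: compactness.} By \eqref{ric},
\begin{equation}\label{fsmall}
|f_{\pm,n}(y,\zeta)|\le C(y)(\im\zeta)^{-1/2}.
\end{equation}
So \eqref{major} shows that $P_n(y,\cdot)/a_n$ is bounded in $\cH$ for each $y$. Since $|1/a_n|\le1$, we have $a_n\to A$ in $\CC_+$. Pass to a subsequence for which $q_n$ has a weak limit $q$ and $P_n(0,\cdot)$ converges in $\CC_+$. Then $P_n(y,\cdot)\to P(y,\cdot)$ for every $y$, where $Pe^{-i\zeta y\sigma_3/2}$ solves \eqref{zs} with potential $q$, and $\det P=A$. Also, $P_n/a_n\to P/A$ weakly in $\cH$.

Divide the second identity in \eqref{jump} by $|a_n|^2$. It becomes a linear relation between $p_n^\pm/a_n$ and $\widetilde p_n^{\,+}/\bar a_n$ whose coefficients are bounded by $1$ and converge in measure. Hence it passes to the limit. In terms of
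\[
Y=(Y^-,Y^+):=P\,e^{i(\zeta^2-y\zeta)\sigma_3/2},
\]
the limiting relation is
\begin{equation}\label{constjump}
Y^-=A\,\widetilde Y^++B\,Y^+\qquad\text{a.e. on }\R .
\end{equation}
The boundary values are attained in $L^2_{\rm loc}$, and $\widetilde Y^+$ is analytic in the lower half-plane. By Morera's theorem, $Y$ is entire in $\zeta$.

\emph{Step 2: the limiting potential.} As in \cite{Its,DZ}, we differentiate in the spectral parameter. The matrix $\Lambda=Y_\zeta Y^{-1}$ is entire. By \eqref{constjump}, $\sigma_1\overline{Y(\bar\zeta)}$ is $Y(\zeta)$ times a constant matrix, so $\|\Lambda(\bar\zeta)\|=\|\Lambda(\zeta)\|$. In $\CC_+$,
\begin{gather*}
\Lambda=P_\zeta P^{-1}+i(\zeta-y/2)P\sigma_3P^{-1},\\
P\sigma_3P^{-1}=\frac1{1-f_-f_+}\begin{pmatrix}1+f_-f_+&-2f_+\\2f_-&-1-f_-f_+\end{pmatrix}.
\end{gather*}
Since $\|P\|\le C(y)(1+|\zeta|)(\im\zeta)^{-1/2}$, Liouville's theorem shows that $\Lambda$ is a polynomial in $\zeta$.

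We have $|a_\pm|\ge1$ and $a_-a_+(1-f_-f_+)=A$. So, by \eqref{fsmall}, $P^{\pm1}$ are bounded for large $\im\zeta$, and $P_\zeta(i\eta)=O(1/\eta)$. Hence $\Lambda_0:=\Lambda-i(\zeta-y/2)\sigma_3$ is $O(\eta^{1/2})$ at $\zeta=i\eta$, and it does not depend on $\zeta$. Its off-diagonal entries now show that $f_\pm(i\eta)=O(1/\eta)$, so its diagonal vanishes. Compare the powers of $\zeta$ in the compatibility condition
\[
\Lambda_y=-\tfrac i2\sigma_3+\bigl[-\tfrac{i\zeta}2\sigma_3+Q,\Lambda\bigr].
\]
We get $\Lambda_0=-2Q$ and $q'=\frac{iy}2q$. Thus $q=ce^{iy^2/4}$. Put $\mathsf w=(2i)^{1/2}c$ and $\nu_0=|\mathsf w|^2$.

\emph{Step 3: the constants.} Set $y=0$. Then
\begin{equation}\label{lz}
Y_\zeta=\begin{pmatrix}i\zeta&-2\bar c\\-2c&-i\zeta\end{pmatrix}Y,\qquad Y_{11}''+(\zeta^2-i-2\nu_0)Y_{11}=0 .
\end{equation}
The columns $Y^-$ and $Y^+$ decay along the rays $\arg\zeta=\frac\pi4$ and $\arg\zeta=\frac{3\pi}4$, respectively. Therefore $a_-(0,\cdot)=\mathsf c\,E_{\nu_0}$. If $c=0$, these decay conditions force $P$ to be a constant diagonal matrix. Then $B=0$ and $\nu=0$, as required.

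Let $c\ne0$ and write $Y^-(0)=\alpha(1,f)$. We have $Y_{21}(0)=-Y_{11}'(0)/(2\bar c)$ and $|\Gamma(\frac12+ix)/\Gamma(ix)|^2=x\tanh\pi x$. So \eqref{weber} gives
\begin{equation}\label{values}
|f|^2=\tanh\frac{\pi\nu_0}2,\qquad 2\alpha^2f=\frac{\sqrt{2\pi}\,\mathsf w\mathsf c^2}{\Gamma(1+i\nu_0)} .
\end{equation}
The vector $\sigma_3\widetilde Y^-(-\zeta)$ solves the system in \eqref{lz} and decays along $\arg\zeta=\frac{3\pi}4$. Its Wronskian with $Y^+$ is therefore zero, and $Y^+(0)=\beta(-\bar f,1)$. Now \eqref{constjump} at $\zeta=0$ and the identity $\det Y=A$ read
\[
2\alpha f=B\beta(1-|f|^2),\qquad\alpha(1+|f|^2)=A\bar\beta(1-|f|^2),\qquad\alpha\beta(1+|f|^2)=A .
\]
The first two relations give $|B/A|=2|f|/(1+|f|^2)$. Since $|A|^2-|B|^2=1$, we obtain $|A|=(1+|f|^2)/(1-|f|^2)=e^{\pi\nu_0}$, that is, $\nu_0=\nu$. The first and the third give $AB=2|A|\alpha^2f$. It remains to use \eqref{values}.
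\end{proof}

\subsection{Transport along free trajectories}
The next lemma is the main estimate. Its constant does not depend on the size of the solution. Define
\[
\Delta_t(\xi,s)=\sum_\pm\bigl|m_\pm(t,2t\xi,s)-m_\pm(0,2t(\xi-s),s)\bigr|,\qquad \xi,s\in\R .
\]

\begin{lemma}\label{transport}
Let $I$ be an interval such that $t|I|^2\ge1$ and $H(z_I)\lesssim t|I|^2$. Put $\lambda_I=t|I|^3$. Then, for $r\ge\lambda_I$,
\begin{equation}\label{tr}
\int_\R\int_I\frac{\Delta_t(\xi,s)}{r+|\xi-s|}\,ds\,d\xi\lesssim\lambda_I\Bigl(\frac{\lambda_I}r\Bigr)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\ell=|I|$, $c=c_I$, and $n=t\ell^2$.

\emph{Step 1: the propagator.} For two points $X_j=(t_j,x_j)$, let
\[
M(z)=P(X_2,z)e^{i\theta\sigma_3/2}P(X_1,z)^{-1},\qquad\theta=(t_2-t_1)z^2-(x_2-x_1)z .
\]
We have $\det M=1$ and, since $|a|\ge1$,
\begin{equation}\label{Mbound}
\log\|M\|\le\log4+|\im\theta|+\sum_{j,\pm}m_\pm(X_j,z)\qquad\text{in }\CC_+ .
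\end{equation}
We claim that $M$ is entire and $M(z)=\sigma_1\overline{M(\bar z)}\sigma_1$. For a Schwartz solution, $Pe^{i(tz^2-xz)\sigma_3/2}$ solves both \eqref{zs} and the second equation of the Lax pair,
\[
\partial_t\psi=\bigl(\tfrac{iz^2}2\sigma_3-zQ+i\sigma_3(Q^2-Q_x)\bigr)\psi .
\]
So $M$ is the propagator from $X_1$ to $X_2$, and the claim holds. For Schwartz approximations of an $L^2$ solution, \eqref{Mbound} and the symmetry bound the subharmonic functions $\log\|M\|$ in $L^1_{\rm loc}(\CC)$. The matrices $M$ thus form a normal family, and the claim follows from (C).

Put $\tau=M_{11}$. For real $s$, we have $M(s)\in SU(1,1)$, so $|\tau|\ge1$ and $\|M\|^{\pm1}=|\tau|\pm|M_{12}|$. Since $|f_\pm|\le1$, the definition of $M$ gives
\begin{equation}\label{mM}
|m_\pm(X_2,s)-m_\pm(X_1,s)|\le\log\|M(s)\|\qquad\text{for a.e. }s .
\end{equation}

\emph{Step 2: two points near one trajectory.} Suppose
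\begin{equation}\label{near}
|t_2-t_1|\le t,\qquad|x_2-x_1-2c(t_2-t_1)|\le2t\ell .
\end{equation}
For $0<\eta\le\ell$, let
\[
\mathcal E=\frac{n\eta}\ell+\sum_j\Bigl(\fe(X_j,z_I)+\frac1\ell\int_I\fe(X_j,s+i\eta)\,ds\Bigr).
\]
We prove that
\begin{equation}\label{two}
\frac1\ell\int_I|m_\pm(X_2,s)-m_\pm(X_1,s)|\,ds\lesssim\sqrt{\mathcal E}+n\mathcal E .
\end{equation}
Recall that the mean of a nonnegative harmonic function in $\CC_+$ over a horizontal segment of length comparable to $\ell$, lying within $O(\ell)$ of $c$, is at most a constant times its value at $z_I$. If $\mathcal E>1$, this and \eqref{ent} bound the left-hand side of \eqref{two} by $O(n+\mathcal E)=O(n\mathcal E)$.

Let $\mathcal E\le1$. Then $m_\pm(X_j,z_I)\lesssim n$. By \eqref{near}, $|\im\theta|\lesssim n$ for $|z-c|\le20\ell$. So \eqref{Mbound} shows that the area mean of $\log\|M\|$ over that disc is $O(n)$. By subharmonicity,
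\begin{equation}\label{Mn}
\log\|M(z)\|\lesssim n,\qquad|z-c|\le10\ell .
\end{equation}
By Lemma~\ref{jensen} from the Appendix, the function
\[
d(s)=\sum_\pm\Bigl|\log\Bigl|\frac{\tau(s\pm i\eta)}{\tau(s)}\Bigr|\Bigr|+\sum_j\fe(X_j,s+i\eta)
\]
has mean $O(\mathcal E)$ on $I$. In view of \eqref{mM}, it is enough to show that $\log\|M(s)\|\lesssim\sqrt d+nd$ on $I$. By \eqref{Mn}, we may assume that $d=d(s)$ is smaller than a suitable absolute constant.

At $z=s+i\eta$, with superscripts referring to $X_1$ and $X_2$, we have
\begin{gather*}
M_{11}=\mu_1-\mu_2f_+^{(2)}f_-^{(1)},\qquad M_{22}=\mu_2-\mu_1f_-^{(2)}f_+^{(1)},\\
\mu_1=a_-^{(2)}a_+^{(1)}e^{i\theta/2}/a,\qquad\mu_2=a_+^{(2)}a_-^{(1)}e^{-i\theta/2}/a .
\end{gather*}
Here $|f_\pm^{(j)}|^2\le d$ and $\mu_1\mu_2=\prod_j(1-f_-^{(j)}f_+^{(j)})^{-1}=1+O(d)$. Since $|M_{22}(z)|=|\tau(\bar z)|$, we have $e^{-d}\le|M_{11}/M_{22}|\le e^d$. This forces $\frac13\le|\mu_1/\mu_2|\le3$. Consequently,
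\[
1\le|\tau(s)|^2\le e^d|M_{11}(z)M_{22}(z)|=1+O(d).
\]
Hence $\|M(s)\|=1+O(\sqrt d)$, and \eqref{two} is proved.

\emph{Step 3: averaging.} By a dyadic summation in $r$, it suffices to show that
\begin{equation}\label{av}
\frac1r\int_{|\xi-c|\le r}\int_I\Delta_t(\xi,s)\,ds\,d\xi\lesssim\lambda_I(\lambda_I/r)^{1/4},\qquad r\ge\lambda_I .
\end{equation}
Add and subtract $m_\pm(0,2tv,s)$, and average over $|v-(\xi-c)|\le\ell/2$. The first difference compares the points $(t,2t\xi)$ and $(0,2tv)$. In the second, substitute $v'=\xi-s$ for fixed $s$ and enlarge the domain to $\{|v'|\le2r,\ |v-v'|\le\ell\}$, which does not depend on $s$. That difference compares $(0,2tv')$ and $(0,2tv)$.

Both pairs satisfy \eqref{near}. In both averages, each $x_j$ is distributed with density $O(1/(tr))$. So, by \eqref{ent}, the average of $\mathcal E$ is
\[
O\Bigl(\frac{n\eta}\ell+\frac n{tr\eta}\Bigr)=O\bigl((\lambda_I/r)^{1/2}\bigr)\qquad\text{for }\ \eta=\sqrt{\ell/(tr)}\le\ell .
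\]
Now \eqref{two} and the Cauchy--Schwarz inequality give \eqref{av}.
\end{proof}

\subsection{End of the proof}
Let $t\ge1$, and let $\Omega$ be any interval of length $1$. By \eqref{ent}, the integral of $m_\pm(t',x,\cdot)$ over the unit interval centered at $c$ is $O(\|u_0\|_2H(c+i)^{1/2})$, uniformly in $t'$ and $x$. This bound is square-integrable in $c$. Therefore, for $L\ge1$,
\begin{equation}\label{far}
\int_\Omega\int_{|v|>L}\frac{m_\pm(t,2t\xi,\xi-v)+m_\pm(0,2tv,\xi-v)}{|v|}\,dv\,d\xi\lesssim\frac{\|u_0\|_2^2}{\sqrt L}.
\end{equation}
Here we integrate first in $v$ for the first term, and first in $\xi$ for the second. Since $\pi\rho_y=m_{\sgn y}(0,y,\cdot)$ and $\|\rho_y\|_1\le\cN(|y|)$, we get
\[
\int_\Omega T_t\,d\xi\lesssim\int_0^1\cN(2\sqrt t\,v)\,dv+\cN(\sqrt t)\log(L\sqrt t)+\frac{\|u_0\|_2^2}{\sqrt L}.
\]
So $T_t\in L^1_{\rm loc}$, and $T_t\to0$ under \eqref{small}. Each $Z_t$ is bounded. We turn to \eqref{formula}.

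\emph{Step 1: blow-up.} Let $w^\flat(t,\xi)$ be the mean of $w(t,\cdot)$ over $(\xi-t^{-1/2},\xi+t^{-1/2})$. For $R\ge1$, put
\[
\Phi_{t,R}(\xi)=2\arg a_-(t,2t\xi,\xi+iRt^{-1/2}).
\]
We claim that
\begin{equation}\label{blow}
w^\flat(t)\,e^{i\Phi_{t,R}}\to W\sgn E_\rho(iR)^2\quad\text{in measure as }t\to\infty .
\end{equation}
Consider the potential
\[
q_{t,\xi}(y)=\sqrt t\,e^{-it\xi^2-i\xi\sqrt t\,y}\,u(t,2t\xi+\sqrt t\,y)=(2i)^{-1/2}e^{iy^2/4}\,w\Bigl(t,\xi+\frac y{2\sqrt t}\Bigr).
\]
Let $z=\xi+\zeta/\sqrt t$. A change of variables in \eqref{zs} shows that the NLFT of $q_{t,\xi}$ is $(a(z),e^{-i\zeta^2}b(z))$, and that its coefficient $a_-(0,\zeta)$ equals $a_-(t,2t\xi,z)$.

Almost every $\xi$ is a point of approximate continuity of $a$ and $b$. Fix such a point. Let $S_{t,\kappa}$ be the set where the Hardy--Littlewood maximal function of $|w(t)|^2$ is at most $\kappa$. If $t_n\to\infty$ and $\xi\in S_{t_n,\kappa}$, then Lemma~\ref{local} applies to $q_{t_n,\xi}$ with $A=a(\xi)$ and $B=b(\xi)$. Along a subsequence, the left-hand side of \eqref{blow} at $\xi$ tends to $\mathsf w\sgn(\mathsf c\,E_\nu(iR))^2$, which is the right-hand side. So the difference of the two sides, multiplied by $\chi_{S_{t,\kappa}}$, tends to zero a.e. Since $|\R\setminus S_{t,\kappa}|\lesssim\|u_0\|_2^2/\kappa$, we get \eqref{blow}.

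\emph{Step 2: splitting the argument.} Let $K(v)=v/(v^2+R^2/t)$. Define $Z_{t,R}$ and $T_{t,R}$ by replacing $(2t)^{-1}$ with $R^2/t$ in $Z_t$ and $T_t$. The differences of the corresponding kernels are integrable and live on the scale $t^{-1/2}$. So, by dominated convergence,
\begin{equation}\label{changeR}
Z_{t,R}-Z_t\to-\rho\log(2R^2),\qquad T_{t,R}-T_t\to0\qquad\text{in }L^1\text{ as }t\to\infty .
\end{equation}
By \eqref{outer}, $\Phi_{t,R}(\xi)=\frac2\pi\int K(v)\,m_-(t,2t\xi,\xi-v)\,dv$. For $v>0$, substitute $m_-=\pi\rho-m_+-\re\mathcal L$, where $\mathcal L=\log(1-f_-f_+)$. We obtain
\begin{equation}\label{split}
|\Phi_{t,R}-Z_{t,R}+T_{t,R}|\le|\mathcal C_{t,R}|+\mathcal D_{t,R},
\end{equation}
where
\[
\mathcal C_{t,R}(\xi)=\int_0^\infty K(v)\,\mathcal L(t,2t\xi,\xi-v)\,dv,\qquad
\mathcal D_{t,R}(\xi)=\int_\R|K(\xi-s)|\,\Delta_t(\xi,s)\,ds .
\]
We show that both terms tend to zero in measure as $R\to\infty$, uniformly in $t\ge1$.

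\emph{Step 3: the term $\mathcal C_{t,R}$.} We have $\re\mathcal L=H-m_--m_+$ and $|\im\mathcal L|\lesssim|f_-f_+|\le m_-+m_+$. So $\mathcal L(t,x,\cdot)\in\mathbf H^1$, and we may move the contour to the ray $\xi-y+iy$, $y>0$. Since $|\mathcal L|\le\log(1+\fe)\le\sqrt{\fe}$,
\[
|\mathcal C_{t,R}(\xi)|\lesssim\int_0^\infty\frac y{y^2+R^2/t}\,\fe(t,2t\xi,\xi-y+iy)^{1/2}\,dy .
\]
The function $\fe$ is subharmonic in $z$. Hence, by \eqref{ent},
\[
\int_\R\fe(t,2t\xi,\xi-y+iy)\,d\xi\lesssim\frac1{y^2}\int_{y/2}^{3y/2}\!\!\int_\R\!\int_\R\fe(t,2t\xi,s+i\eta)\,d\xi\,ds\,d\eta\lesssim\frac{\|u_0\|_2^2}{ty^2}.
\]
Minkowski's inequality gives $\|\mathcal C_{t,R}\|_2\lesssim\|u_0\|_2/R$.

\emph{Step 4: the term $\mathcal D_{t,R}$.} Let $\mathcal I$ be the partition from Lemma~\ref{stop} in the Appendix. Take parameters $L,N,\Theta\ge1$ and assume that $R\ge N\Theta^3$. By that lemma, the set
\[
\mathcal B=\bigcup_{I\in\mathcal I,\ |I|>\Theta t^{-1/2}}[c_I-N\lambda_I,\,c_I+N\lambda_I]
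\]
has measure at most $2N\delta(\Theta)$. If $\xi\notin\mathcal B$ and $s\in I\in\mathcal I$, then
\[
|K(\xi-s)|\lesssim(N\lambda_I+|\xi-s|)^{-1}.
\]
Indeed, $N\lambda_I\le Rt^{-1/2}$ if $|I|\le\Theta t^{-1/2}$, and $|\xi-s|\ge N\lambda_I/2$ otherwise. Apply \eqref{tr} with $r=N\lambda_I$ to the intervals within distance $L$ of $\Omega$. The sum of their $\lambda_I$ is $O(L+\|u_0\|_2^2)$. For the remaining $s$, use \eqref{far}. This gives
\[
\int_{\Omega\setminus\mathcal B}\mathcal D_{t,R}\,d\xi\lesssim\frac{L+\|u_0\|_2^2}{N^{1/4}}+\frac{\|u_0\|_2^2}{\sqrt L}.
\]
Choosing $L$, $N$, and $\Theta$ large, in this order, proves the claim.

\emph{Step 5: convergence in norm.} Combine \eqref{blow}, \eqref{changeR}, \eqref{split}, and \eqref{Easy}, letting first $t\to\infty$ and then $R\to\infty$. We get $w^\flat(t)e^{iZ_t-iT_t}\to W$ in measure. By \eqref{planch},
\[
\|w^\flat(t)\|_2\le\|w(t)\|_2=\|u_0\|_2=\|W\|_2 .
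\]
So the convergence holds in $L^2$, and $\|w^\flat(t)\|_2\to\|u_0\|_2$.

Let $h_t=e^{-it\partial_x^2}u(t)$. The functions $e^{it\xi^2}\widehat u(t)$, $w(t)$, and $w^\flat(t)$ are the Fourier transforms of
\[
h_t,\qquad e^{ix^2/(4t)}h_t,\qquad\frac{\sin(x/\sqrt t)}{x/\sqrt t}\,e^{ix^2/(4t)}h_t .
\]
Thus the convergence of the norms means that $\int\min(1,x^2/t)|h_t|^2dx\to0$. The three functions therefore differ by $o(1)$ in $L^2$, and the theorem is proved. \qed

\section{Proof of Theorem \ref{weight}}\label{s3}

\emph{Sufficiency.} Condition \eqref{small} holds. By Theorem~\ref{main}, we only need to show that $Z_t-\rho\log t\to Z_\infty$ in $L^1_{\rm loc}$. Let $k_t(v)=v/(v^2+(2t)^{-1})$. Since $2\int_0^1k_t\,dv=\log(1+2t)$, this amounts to the convergence of
\begin{equation}\label{loc}
\int_0^1k_t(v)\bigl(\rho(\xi-v)-\rho(\xi)\bigr)dv .
\end{equation}

For $R\ge1$, the coefficient $a$ of $u_0\chi_{(-R,R)}$ is entire. Its modulus is at least $1$ on $\R$ and at most $\exp(\sqrt{2R}\,\|u_0\|_2+2R|\im z|)$ in $\CC$. Put $\varphi=\sqrt\rho$. By Lemma~\ref{jensen} and \eqref{trunc}, for every bounded interval $\Omega$,
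\[
\int_\Omega|\varphi(\xi-v)-\varphi(\xi)|^2d\xi\lesssim\cN(R)+R\sqrt v,\qquad0<v\le1 .
\]
Take $R=v^{-1/4}$. Our assumption gives $\int_1^\infty\cN(R)\log(2R)\,dR/R<\infty$, so
\begin{equation}\label{besov}
\int_0^1\int_\Omega|\varphi(\xi-v)-\varphi(\xi)|^2\,d\xi\,\log\frac2v\,\frac{dv}v<\infty .
\end{equation}
By Plancherel's theorem, $\log(2+|x|)\,\widehat{\chi\varphi}(x)\in L^2$ for every $\chi\in C_c^\infty(\R)$. Now write
\[
\rho(\xi-v)-\rho(\xi)=\bigl(\varphi(\xi-v)-\varphi(\xi)\bigr)^2+2\varphi(\xi)\bigl(\varphi(\xi-v)-\varphi(\xi)\bigr).
\]
The contribution of the first term to \eqref{loc} converges in $L^1(\Omega)$ by \eqref{besov}. On $\Omega$, the second contributes $2\varphi$ times the image of $\chi\varphi$ under the multiplier $\int_0^1k_t(v)(e^{-ivx}-1)\,dv$, where $\chi=1$ on $\Omega+[-1,0]$. These multipliers converge pointwise and are uniformly $O(\log(2+|x|))$. So this contribution converges in $L^1(\Omega)$ as well. The kernels $v^{-1}\chi_{v>\epsilon}$ give the same limit as $\epsilon\to0$, which proves \eqref{zinf}.

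\emph{Sharpness.} The maps $G_t(u_0)=e^{i\rho\log t}e^{it\xi^2}\widehat u(t)$ are continuous on $L^2$ by (C). If $u$ has a final state $V$, then $|V|^2=\rho$ by Theorem~\ref{main}, and $G_t(u_0)\to V$. Suppose that such data are not meager in the weighted space. Then, for some $\delta,t_0>0$, the closed set
\[
\{u_0:\ \|u_0\|_2\ge2\delta,\ \ \|G_t(u_0)-G_{t_0}(u_0)\|_2\le\delta\ \text{ for all }t\ge t_0\}
\]
has an interior point $\phi\in C_c^\infty(\R)$. Fix $A>0$ and let
\[
\phi_X=\phi+\epsilon\,\phi(\cdot-X),\qquad\epsilon=A/\log X .
\]
Along some sequence $X\to\infty$, we have $\phi_X\to\phi$ in the weighted norm. Along it, the final states satisfy
\begin{equation}\label{baire}
\limsup\|V[\phi_X]-V[\phi]\|_2\le2\delta .
\end{equation}

Let $(a,b)$ and $(a_\epsilon,b_\epsilon)$ be the NLFTs of $\phi$ and $\epsilon\phi$. The coefficient $a$ of $\phi_X$ is $aa_\epsilon+b\bar b_\epsilon e^{iX\xi}$. Uniformly on $\R$, $a_\epsilon=1+O(\epsilon^2)$ and $b_\epsilon=\sqrt{2\pi}\,\epsilon\widehat\phi+O(\epsilon^2)$. So
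\[
\rho[\phi_X]=\rho[\phi]+\epsilon\re(he^{iX\xi})+\beta_X,\qquad h=\sqrt{2/\pi}\;\overline{\widehat\phi}\,b/a,
\]
with $\|\beta_X\|_\infty=O(\epsilon^2)$ and $\|\beta_X'\|_\infty=O(X)$. In the first integral in \eqref{zinf}, $\beta_X$ contributes $O(\epsilon^2\log X+1/X)=o(1)$. The other terms of \eqref{zinf} converge, because $\rho[\phi_X]\to\rho[\phi]$ in $L^1\cap L^\infty$. Since $\int_0^1(e^{-iXv}-1)\,dv/v=-\log X+O(1)$, we obtain
\[
V[\phi_X]=V[\phi]\exp\bigl(2iA\re(he^{iX\xi})\bigr)+o(1)\quad\text{in }L^2 .
\]
Therefore $\|V[\phi_X]-V[\phi]\|_2^2\to2\int\rho[\phi]\,(1-J_0(2A|h|))\,d\xi$, where $J_0$ is the Bessel function. Since $h\ne0$ a.e., this limit tends to $2\|\phi\|_2^2\ge8\delta^2$ as $A\to\infty$. That contradicts \eqref{baire}. \qed

\section{Proof of Theorem \ref{wave}}\label{s4}

We may assume that $s<1$. Put $r_+=-b/a$ and $r_-=\bar b/a$.

\emph{Part (a).} Let $\rho=|V|^2\in L^1\cap L^\infty\cap H^s$. Define $a$ by \eqref{outer} with $H=\pi\rho$, and define $Z_\infty$ by \eqref{zinf}. Then $\arg a\in H^s$. For $0<s'<s$, we have $\|\rho(\cdot-v)-\rho\|_{H^{s'}}\lesssim v^{s-s'}$, and the last term in \eqref{zinf} is in $H^1$. So $Z_\infty\in H^{s'}$ and $Z_t-\rho\log t\to Z_\infty$ in measure.

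By Theorem~\ref{main}, a solution satisfying \eqref{small} has the final state $V$ if and only if $W=Ve^{iZ_\infty}$. This relation determines $b\in L^2\cap L^\infty$, and Lemma~\ref{inverse} gives exactly one $u_0$ with that NLFT. It remains to check \eqref{small} for this $u_0$. Each $r_\pm$ is the product of $V$ or $\bar V$, a smooth function of $\rho$, and a factor $e^{i\vartheta}$ with real $\vartheta\in H^{s'}$. Hence $r_\pm\in H^{s'}$, and \eqref{tail} gives $\cN(R)\lesssim R^{-2s'}$.

\emph{Part (b).} Keep $a,b,r_\pm$ from part (a). Now $r_\pm$ vanish at infinity and belong to $C^\alpha\cap H^\alpha$ for some $\alpha\in(0,\frac12)$. Replacing $b$ by $be^{-ig}$, with real $g$, preserves $\rho$ and $Z_t$ and multiplies $W$ by $e^{-ig}$. So, by Theorem~\ref{main}, the new datum produces the final state $V$ provided that its tail phase satisfies
\begin{equation}\label{goal}
T_t\to g\quad\text{in }L^1_{\rm loc}.
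\end{equation}
We solve \eqref{goal} by an iteration in the spirit of convex integration.

\emph{Step 1: construction.} Let $g_*\ge0$ be smooth and supported in a compact set $S\subset\{V\ne0\}$. Put
\[
\gamma=\sqrt{2\pi}/|r_+|,\qquad A=\max_S\gamma,\qquad\epsilon_j=2^{-j/2},\qquad X_j=\exp(2^j).
\]
Take a large $J$, let $g_J=g_*$, and define for $j>J$
\[
h_j=\gamma\,\bigl(\sqrt{g_{j-1}}-A\epsilon_j\bigr)_+,\qquad g_j=g_{j-1}+\epsilon_jh_j\cos(X_j\xi).
\]
These functions are supported in $S$. Where $h_j\ne0$, we have $\epsilon_jh_j\le A\epsilon_j\sqrt{g_{j-1}}\le g_{j-1}$. So $g_j\ge0$ and $\sqrt{g_j}\le\sqrt{g_{j-1}}+A\epsilon_j$. It follows that
\begin{equation}\label{gconv}
g_j\to g\ \text{ and }\ h_j\to\gamma\sqrt g\ \text{ uniformly},\qquad\|g-g_*\|_\infty\le C\epsilon_J,
\end{equation}
with $C$ independent of $J$. The maps $x\mapsto\epsilon_j(\sqrt x-A\epsilon_j)_+$ are uniformly Lipschitz. Therefore $\|g_j\|_{C^\alpha}\lesssim\|g_{j-1}\|_{C^\alpha}+X_j^\alpha$, and
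\begin{equation}\label{holder}
\|g_{j-1}\|_{C^\alpha}+\|\epsilon_jh_j\|_{C^\alpha}\lesssim X_{j-1}^\alpha=X_j^{\alpha/2}.
\end{equation}

\emph{Step 2: the tails.} From now on, $u_0$ is the datum with NLFT $(a,be^{-ig})$, and $\rho_y$, $\cN$, $b_\pm$, $T_t$ refer to it. Its reflection coefficients are $r_\pm e^{\mp ig}$. By telescoping,
\[
r_\pm e^{\mp ig}=r_\pm e^{\mp ig_{j-1}}+\sum_{l\ge j}\epsilon_l\phi_l^\pm\bigl(e^{iX_l\xi}+e^{-iX_l\xi}\bigr)+O_{L^2}(\epsilon_j^2),\qquad
\phi_l^\pm=\mp\tfrac i2r_\pm e^{\mp ig_{l-1}}h_l .
\]
By \eqref{gconv}, the $\phi_l^\pm$ converge uniformly to functions $\phi^\pm$ with $|\phi^\pm|^2=\pi g/2$. Let
\begin{equation}\label{goody}
e^{j^2}X_{j-1}\le y\le X_j/2 .
\end{equation}
We use \eqref{holder} and the bound $\|\widehat F\|_{L^2(|x|>y)}\lesssim\sup_{|v|\le1/y}\|F(\cdot+v)-F\|_2$. They show that the frequencies of $r_\pm e^{\mp ig_{j-1}}$ outside $[-y,y]$ have $L^2$ norm $O(e^{-\alpha j^2})$. Likewise, those of $\epsilon_l\phi_l^\pm$ outside $[-X_l/2,X_l/2]$ have norm $O(X_l^{-\alpha/2})$. So, as $j\to\infty$, uniformly in \eqref{goody},
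\[
\PP\bigl(r_\pm e^{\mp ig}e^{iy\xi}\bigr)=e^{iy\xi}\phi^\pm\,\Sigma_j+o_{L^2}(\epsilon_j),\qquad\Sigma_j(\xi):=\sum_{l\ge j}\epsilon_le^{-iX_l\xi}.
\]
By \eqref{born}, the same formula holds for $\overline{b_\pm(\pm y,\cdot)}$. Recall that $2\pi\rho_{\pm y}=\log(1+|b_\pm(\pm y,\cdot)|^2)$. Since $\sqrt{\log(1+x^2)}$ is Lipschitz and $\|\Sigma_j\|_\infty\lesssim\epsilon_j$, we get
\begin{equation}\label{rhoy}
\rho_{\pm y}=\tfrac14\,g\,|\Sigma_j|^2+o_{L^1}(2^{-j}).
\end{equation}
In particular, $\cN(y)\lesssim2^{-j}$ in the range \eqref{goody}. Since $\cN$ is monotone, \eqref{big} follows.

\emph{Step 3: the tail phase.} Define $j(y)$ by $X_{j(y)-1}\le|y|<X_{j(y)}$. By \eqref{big} and \eqref{far}, we make an error $o(1)$ in $L^1_{\rm loc}$ if we restrict the integral defining $T_t$ to
\[
U_t=\{v:\ t^{-1/2}<|v|<1/\log t\}
\]
and replace its kernel by $1/|v|$. On $U_t$, the index $j=j(2tv)$ takes at most two values, and $2^j$ is comparable to $\log t$. The part of $U_t$ where $y=2t|v|$ violates \eqref{goody} has $dv/|v|$-measure $O(j^2)$, so it contributes $O(j^22^{-j})$. Thus \eqref{rhoy} and the uniform continuity of $g$ give
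\[
T_t(\xi)=\frac{g(\xi)}2\int_{U_t}\bigl|\Sigma_{j(2tv)}(\xi-v)\bigr|^2\frac{dv}{|v|}+o(1).
\]
The cross terms in $|\Sigma_j|^2$ have frequencies at least $X_j^2/2\ge t/2$. Integrating by parts, we see that they contribute $O(t^{-1/2})$. The diagonal terms add up to $\mathfrak n(\log(2t|v|))$, where $\mathfrak n(\lambda)=\sum_{2^l>\lambda}2^{-l}$. Hence
\[
T_t=g\int_{\frac12\log t}^{\log t}\mathfrak n(\lambda)\,d\lambda+o(1).
\]
Since $\mathfrak n(2\lambda)=\mathfrak n(\lambda)/2$, the integral does not depend on $t$. Taking $\log t=2^j$ shows that it equals $1$. This proves \eqref{goal}.

\emph{Step 4: density.} If $\rho[q]=|V|^2$, the NLFT of $q$ is $(a,be^{-i\vartheta})$ with a measurable $\vartheta:\R\to[0,2\pi)$. Choose $g_*$ so that $\|b(e^{-ig_*}-e^{-i\vartheta})\|_2$ is small, and then take $J$ large. By \eqref{gconv} and the continuity in Lemma~\ref{inverse}, the resulting $u_0$ can be made arbitrarily close to $q$. \qed

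\section{Appendix}

\begin{lemma}\label{jensen}
Let $\tau$ be entire, $|\tau(c_I)|\ge1$, and $|\tau(z)|\le e^n$ for $|z-c_I|\le10|I|$. Then, for $|h|\le|I|$,
\[
\frac1{|I|}\int_I\Bigl|\log\Bigl|\frac{\tau(s+h)}{\tau(s)}\Bigr|\Bigr|\,ds\lesssim
\begin{cases}n\,|h|/|I|,&h\in i\R,\\ n\,(|h|/|I|)^{1/2},&h\in\R .\end{cases}
\]
\end{lemma}

\begin{proof}
Rescale so that $I=[-\frac12,\frac12]$. By Jensen's formula, $\tau$ has $N\lesssim n$ zeros $z_j$ in $|z|\le4$. Write $\tau=\tau_0\prod(z-z_j)$. Then $|\tau_0|\le e^n$ in $|z|\le10$ and $|\tau_0(0)|\ge4^{-N}$. By Harnack's inequality, the gradient of $\log|\tau_0|$ is $O(n)$ in $|z|\le2$. For imaginary $h$, each zero contributes at most $\pi|h|$, because $\int_\R\bigl|\log|\frac{s+iy_1}{s+iy_2}|\bigr|\,ds=\pi\bigl||y_1|-|y_2|\bigr|$. For real $h$, it contributes $O(|h|\log(2/|h|))$.
\end{proof}

The next lemma is a decomposition of Calder\'on--Zygmund type. Recall that $\lambda_I=t|I|^3$ and
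\begin{equation}\label{poisson}
H(z_I)=\int_\R\frac{|I|\,\rho(s)}{|I|^2+(s-c_I)^2}\,ds .
\end{equation}

\begin{lemma}\label{stop}
For each $t>0$, there is a partition $\mathcal I$ of $\R$ into intervals such that $t|I|^2\ge1$, $H(z_I)\lesssim t|I|^2$, and
\[
\sum_{I\in\mathcal I,\ |I|>\Theta t^{-1/2}}\lambda_I\le\delta(\Theta),\qquad\Theta\ge1 .
\]
Here $\delta$ does not depend on $t$, $\delta(\Theta)\lesssim\|\rho\|_1$, and $\delta(\Theta)\to0$ as $\Theta\to\infty$.
\end{lemma}

\begin{proof}
Consider the dyadic intervals $2^jt^{-1/2}[k,k+1)$ with $j\ge0$. Call $I$ heavy if $H(z_I)>t|I|^2$. Heavy intervals satisfy $\lambda_I<\|\rho\|_1$, so their lengths are bounded. Let $\mathcal I$ consist of the maximal elements among the intervals that are heavy or have $j=0$. The parent of $I\in\mathcal I$ is not heavy. So $H(z_I)\lesssim t|I|^2$ by Harnack's inequality, and $\int_I\rho\lesssim\lambda_I$.

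We first show that $|I|\gtrsim|J|$ whenever $I,J\in\mathcal I$ and $I$ meets $3J$. We may assume that $J$ is heavy. If a dyadic interval $I'$ of length $\beta|J|$, $\beta\le1$, meets $3J$, then \eqref{poisson} gives $H(z_{I'})\gtrsim\beta H(z_J)>\beta^{-1}t|I'|^2$. For a small absolute $\beta$, all such $I'$ are heavy, and the claim follows.

Now let $I\in\mathcal I$ be heavy. The intervals $J\in\mathcal I$ with $|J|\le\kappa|I|$, $\kappa\le1$, satisfy $\int_J\rho\lesssim\kappa^2t|I|^2|J|$. So they contribute $O(\kappa^2t|I|^2)$ to \eqref{poisson}. For a small absolute $\kappa$, we get
\begin{equation}\label{absorb}
\lambda_I\le2\sum_{J\in\mathcal I,\ |J|>\kappa|I|}\ \int_J\frac{|I|^2\rho(s)}{|I|^2+(s-c_I)^2}\,ds .
\end{equation}
For $s\in J$, the sum of $|I|^2/(|I|^2+(s-c_I)^2)$ over $I\in\mathcal I$ with $|I|<|J|/\kappa$ is $O(1)$. Indeed, only $O(1)$ of these intervals meet $3J$, and the others contribute at most $C|J|\int_{|v|>|J|}v^{-2}dv$. Summing \eqref{absorb}, we obtain
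\[
\sum_{|I|>\Theta t^{-1/2}}\lambda_I\lesssim\int_F\rho\,ds,\qquad F=\bigcup\{J\in\mathcal I:|J|>\kappa\Theta t^{-1/2}\}.
\]
In particular, the sum is $O(\|\rho\|_1)$. For $\kappa\Theta\ge1$, this in turn gives $|F|\lesssim(\kappa\Theta)^{-2}\|\rho\|_1$. The absolute continuity of the integral finishes the proof.
\end{proof}

The last lemma is the usual Marchenko theory for bounded $a$; see \cite{TT} for the discrete case. We include a proof in the form that was used above. As before, $r_+=-b/a$ and $r_-=\bar b/a$.

\begin{lemma}\label{inverse}
Let $b\in L^2\cap L^\infty$, and define $a$ by \eqref{outer} with $H=\frac12\log(1+|b|^2)$. Then $(a,b)$ is the NLFT of exactly one $q\in L^2(\R)$. The map $b\mapsto q$ is $L^2$-continuous on each set where $\|b\|_\infty$ is bounded, and
\begin{equation}\label{tail}
\|q\|_{L^2(\pm x>y)}\le\|a\|_\infty^2\,\|\PP(r_\pm e^{iy\xi})\|_2 .
\end{equation}
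If $r_\pm$ are continuous and vanish at infinity, then
\begin{equation}\label{born}
\bigl\|\overline{b_\pm(\pm y,\cdot)}-\PP(r_\pm e^{iy\xi})\bigr\|_2=o(1)\,\|\PP(r_\pm e^{iy\xi})\|_2,\qquad y\to+\infty .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Uniqueness.} Let $P_1,P_2$ be the Jost matrices of two such potentials at a point $x$. Since $a$ is bounded, their entries are in $\cH$ by Lemma~\ref{basic}. So the entries of $F=P_2P_1^{-1}$ are in $(z+i)^2\mathbf H^1$. By \eqref{jump}, $F=\sigma_1\bar F\sigma_1$ on $\R$. Hence $F$ extends by reflection to an entire function, and it is a polynomial by Liouville's theorem. It tends to the identity along the imaginary axis, so $P_1=P_2$. This holds for all $x$, and the potentials coincide.

\emph{Existence.} Relation \eqref{jump} implies
\[
\bar a_\pm=a_\mp/a+r_\pm e^{\pm i\xi x}b_\pm,\qquad\bar b_\pm=b_\mp/a+r_\pm e^{\pm i\xi x}a_\pm .
\]
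For Schwartz $q$, we have $a_\pm-1,\,b_\pm\in\mathbf H^2$. Applying $\PP$ at $x=\pm y$, we get
\begin{equation}\label{march}
\bar a_\pm-1=\PP(r_\pm e^{iy\xi}b_\pm),\qquad\bar b_\pm=\PP(r_\pm e^{iy\xi})+\PP\bigl(r_\pm e^{iy\xi}(a_\pm-1)\bigr).
\end{equation}
With $k=\|r_\pm\|_\infty$, so that $1-k^2=\|a\|_\infty^{-2}$, this gives
\begin{equation}\label{apriori}
\|a_\pm-1\|_2\le k\|b_\pm\|_2,\qquad\|b_\pm\|_2\le(1-k^2)^{-1}\|\PP(r_\pm e^{iy\xi})\|_2 .
\end{equation}
Now \eqref{tail} follows from \eqref{planch}.

Every Schwartz function of modulus less than $1$ is the coefficient $r_+$ of a Schwartz potential (see \cite{FT} and \cite[Section 2]{BD}). Approximate the given $r_+$ in $L^2$ by Schwartz functions bounded by $k$, and let $q_n$ be their potentials. Then $\rho[q_n]$ converges in $L^1\cap L^2$, so $\arg a_n$ and $r_{-,n}$ converge in $L^2$. By \eqref{tail}, the $q_n$ have uniformly small tails. By (C), any weak limit $q$ has NLFT $(a,b)$. By \eqref{planch} and uniqueness, $q_n\to q$ in norm. Relations \eqref{march} pass to the weak limit in $\mathbf H^2$, so \eqref{apriori} and \eqref{tail} hold for $q$. The same compactness argument now gives the continuity of $b\mapsto q$.

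Finally, a continuous function that vanishes at infinity is a uniform limit of functions with compactly supported Fourier transform. So the norm of $F\mapsto\PP(r_\pm e^{iy\xi}F)$ on $\mathbf H^2$ tends to zero as $y\to+\infty$. Then \eqref{born} follows from \eqref{march} and \eqref{apriori}.
\end{proof}

\end{document}
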